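# Admissible minimax estimation of a normal covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S\sim W_p(n,\Sigma)$ with $n\ge p\ge2$. For every such $n$ and $p$ we construct an estimator of $\Sigma$ that is both admissible and minimax under Stein's loss. It is equivariant under rotations and changes of scale, and it strictly dominates the sample covariance matrix and the James–Stein estimator. We also prove that a proper Bayes minimax estimator exists if and only if $p\ge3$. The construction starts from a generalized Bayes minimax estimator in closed form.

## 1. Introduction

Let $S$ be a Wishart matrix with $n$ degrees of freedom and positive definite $p\times p$ parameter $\Sigma$, where $n\ge p\ge 2$ are integers. Stein's loss and its risk are

$$L(\hat\Sigma,\Sigma)=\operatorname{tr}(\hat\Sigma\Sigma^{-1})-\log\det(\hat\Sigma\Sigma^{-1})-p,\qquad R(\hat\Sigma,\Sigma)=\mathbb E_\Sigma L(\hat\Sigma,\Sigma).$$

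Write $S=\Gamma\operatorname{diag}(l_i)\Gamma'$ with $\Gamma$ orthogonal and $l_1\ge\dots\ge l_p$. Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $\Sigma$, and put

$$\Omega=\Sigma^{-1},\qquad x_i=\log l_i,\qquad \theta_i=\log\lambda_i,\qquad d_i=n+p+1-2i .$$

Admissibility always means admissibility among all estimators. By convexity and sufficiency, it is enough to compare with nonrandomized functions of $S$.

### Previous results

James and Stein [10] showed that $S/n$ is not minimax. The minimax risk is

$$R^*=\sum_i\left(\log d_i-\mathbb E\log\chi^2_{n-i+1}\right).$$

It is the constant risk of $T\operatorname{diag}(1/d_i)T'$, where $S=TT'$ is the Cholesky factorization; see [13] for a proof. That estimator is generalized Bayes, but it depends on the coordinates and is inadmissible.

Orthogonally equivariant minimax improvements were given by Stein [19], Takemura [21], Dey and Srinivasan [7] and Perron [14]. Sheena and Takemura [15] showed that orthogonally equivariant estimators that fail to preserve the order of the eigenvalues are inadmissible. Orthogonally invariant Bayesian procedures were developed in [8, 22, 1, 9], and asymptotic optimality in high dimension in [12]. Komaki [11] studied superharmonic priors for prediction in the $2\times2$ Wishart model.

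Complete class theory guarantees that admissible minimax rules exist, but it does not identify one. To my knowledge none has been exhibited for any $p\ge2$, and it has not been known whether a proper Bayes estimator can be minimax. For a normal mean, the corresponding questions were answered by Brown [4] and Strawderman [20]; there, proper Bayes minimax estimators exist from dimension five on.

Sheena and Takemura [16] considered admissibility for the narrower problem of estimating the eigenvalues of $\Sigma$. Proposition 4 shows that their theorem is incorrect as stated and supplies a replacement.

### New results

Let $G$ be a $p\times(n-p+1)$ matrix, and let $B_1,B_2$ be skew-symmetric $p\times p$ matrices. Let $\nu_0$ be the image of Lebesgue measure on $(G,B_1,B_2)$ under

$$\Omega=GG'+B_1B_1'+B_2B_2' .$$

Our basic prior is $\pi_0(d\Omega)\propto(\det\Omega)^{-n/2}\nu_0(d\Omega)$. Define

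$$t_{ij}=\frac{l_i-l_j}{l_i+l_j}=\tanh\frac{x_i-x_j}2,\qquad u_i=n+\sum_jt_{ij},\qquad \hat\Sigma_0=\Gamma\operatorname{diag}(l_i/u_i)\Gamma' .$$

**Theorem 1.** *The estimator $\hat\Sigma_0$ is generalized Bayes for $\pi_0$ and is minimax. For every $\Sigma$,*

$$R(\hat\Sigma_0,\Sigma)\le R^*-\frac16\,\mathbb E_\Sigma\sum_i\sum_{j\ne i}\frac{1-|t_{ij}|}{u_i^2}<R^* .$$

*It is admissible if and only if $p=2$.*

For $p\ge3$ we reweight the prior. Put $\pi_H=H(\theta)^2\pi_0$, where

$$H(\theta)=\frac{A+\sum_{k=1}^{p-1}(1+\theta_k-\theta_{k+1})^{3/4}}{\left(A^4+r(\theta)^2\right)^{\beta/2}},\qquad\beta=N-\tfrac23. \tag{1}$$

We use two choices of $N$ and $r$:

- **(P)** $N=p$ and $r(\theta)^2=\sum_i d_i^2\theta_i^2$.
- **(S)** $N=p-1$ and $r(\theta)^2=\min_{c\in\mathbb R}\sum_i d_i^2(\theta_i-c)^2$.

Let $\hat\Sigma_H=(\mathbb E[\Omega\mid S])^{-1}$, with the posterior taken under $\pi_H$.

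**Theorem 2.** *Let $n\ge p\ge3$. There are constants $A_0$ and $C$, depending only on $(n,p)$, such that for every $A\ge A_0$, in both cases:*

1. *$\hat\Sigma_H$ is admissible, minimax and orthogonally equivariant, and $R(\hat\Sigma_H,\Sigma)<R^*$ for every $\Sigma$.*
2. *$(1-C/A)\hat\Sigma_0\preceq\hat\Sigma_H\preceq(1+C/A)\hat\Sigma_0$ for every $S$.*

*In case (P) the prior has finite mass, so $\hat\Sigma_H$ is proper Bayes. In case (S) the estimator is scale equivariant.*

**Theorem 3.** *If $p=2$, no proper Bayes estimator is minimax. No invariance of the prior is assumed.*

Thus a proper Bayes minimax estimator exists exactly when $p\ge3$, whatever the sample size. All these statements hold in finite samples. I have not computed a numerical value of $A_0$.

**Proposition 4.** *Under the eigenvalue loss $\sum_i(\hat\lambda_i/\lambda_i-1)^2$, the estimator in [16, Theorem 1] is inadmissible for all $n\ge p\ge2$. The estimator*

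$$\hat\lambda_i=\mathbb E[\lambda_i^{-1}\mid S]\big/\mathbb E[\lambda_i^{-2}\mid S]$$

*is admissible, is scale equivariant, and has bounded risk. Here the prior is $\pi_0$ if $p=2$, and the prior of Theorem 2(S) if $p\ge3$.*

The proof of minimaxity has two steps. Section 3 shows that the unbiased estimate of $R(\hat\Sigma_0,\Sigma)-R^*$ is negative, with a definite margin whenever two sample eigenvalues are close. Section 4 shows that reweighting the prior by $H^2$ changes this estimate by $8\sum_i d_i^{-2}\partial_i^2H/H$, up to a controlled error. This is an analogue of Stein's superharmonicity criterion for a normal mean [18]. The margin from the first step absorbs the error where eigenvalues are close, so $H$ needs no boundary condition there.

## 2. Risk and Bayes identities

Put

$$\mathcal C=\{x:x_1\ge\dots\ge x_p\},\qquad z(x)=1+\min_k(x_k-x_{k+1}),\qquad g(v)=v-1-\log v .$$

We write $\partial_i=\partial/\partial x_i$ and $\Delta=\sum_i d_i^{-2}\partial_i^2$. Positive constants $c,C$ may change from line to line and may always depend on $(n,p)$.

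We have $1\le u_i\le 2n$, and all derivatives of $u_i$ are bounded. On $\mathcal C$, $u_i=d_i+O(e^{-z})$ and $\nabla u_i=O(e^{-z})$.

### The unbiased estimate of risk

The following identity is due to Stein and Haff; see [19, 8].

**Lemma 5.** *Let $\hat\Sigma=\Gamma\operatorname{diag}(l_i\psi_i(x))\Gamma'$, where the $\psi_i$ are $C^1$ on $\mathcal C$, have bounded gradients, and are bounded above and away from zero. Then $R(\hat\Sigma,\Sigma)-R^*=\mathbb E_\Sigma U(\psi)$, where*

$$U(\psi)=\sum_i\left[n\psi_i-1-\log(d_i\psi_i)+2\partial_i\psi_i\right]+\sum_{i<j}\frac{\psi_i-\psi_j}{t_{ij}} . \tag{2}$$

*Proof.* With respect to $dx\,d\Gamma$, where $d\Gamma$ is Haar probability measure, the density of $(x,\Gamma)$ is proportional to

$$\prod_i e^{nx_i/2}\prod_{i<j}\sinh\frac{x_i-x_j}2\;\exp\Big(-\frac12\sum_i l_i(\Gamma'\Omega\Gamma)_{ii}\Big).$$

It vanishes on the boundary of $\mathcal C$ and decays exponentially at infinity. Integration by parts in $x_i$ gives

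$$\mathbb E\left[\psi_il_i(\Gamma'\Omega\Gamma)_{ii}\right]=\mathbb E\Big[2\partial_i\psi_i+n\psi_i+\sum_{j\ne i}\psi_i/t_{ij}\Big].$$

Sum over $i$ and use $\mathbb E\log\det(S\Omega)=\sum_i\mathbb E\log\chi^2_{n-i+1}$. ∎

Let $U_0$ denote (2) for $\psi_i=1/u_i$. If $\psi_i=1/u_i+\gamma_i$, then $\sum_i(n-u_i)\gamma_i=-\sum_{i<j}t_{ij}(\gamma_i-\gamma_j)$. Hence

$$U(\psi)-U_0=2\sum_i\partial_i\gamma_i+\sum_{i<j}\frac{1-t_{ij}^2}{t_{ij}}(\gamma_i-\gamma_j)+\sum_i g(1+u_i\gamma_i). \tag{3}$$

### Bayes rules

For a prior $\pi$ let

$$m_\pi(S)=\int(\det\Omega)^{n/2}e^{-\operatorname{tr}(S\Omega)/2}\,\pi(d\Omega).$$

When finite on the positive definite cone, this Laplace transform is smooth and log-convex. The Bayes rule is $\hat\Sigma_\pi=(\mathbb E[\Omega\mid S])^{-1}=(-2\nabla\log m_\pi)^{-1}$, because

$$\mathbb E\big[L(\hat\Sigma,\Sigma)-L(\hat\Sigma_\pi,\Sigma)\,\big|\,S\big]=L(\hat\Sigma,\hat\Sigma_\pi). \tag{4}$$

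If $\pi$ is finite and $\hat\Sigma$ has bounded risk, integrating (4) against the marginal measure of $S$ gives $\int[R(\hat\Sigma,\cdot)-R(\hat\Sigma_\pi,\cdot)]\,d\pi$.

The measure $\nu_0$ is orthogonally invariant. It is concentrated on positive definite matrices, since $\det\Omega$ is a nonzero polynomial in $(G,B_1,B_2)$; see the proof of Lemma 7. For $S=\operatorname{diag}(l_i)$ and skew-symmetric $B$,

$$\operatorname{tr}(SBB')=\sum_{i<j}(l_i+l_j)B_{ij}^2.$$

Gaussian integration therefore gives

$$m_0(S):=m_{\pi_0}(S)\propto(\det S)^{-(n-p+1)/2}\prod_{i<j}(l_i+l_j)^{-1}. \tag{5}$$

Consequently $-2\partial_i\log m_0=n-p+1+2\sum_{j\ne i}l_i/(l_i+l_j)=u_i$. So $\hat\Sigma_0$ is generalized Bayes for $\pi_0$.

Multiply (5) by $(\det S)^{(n-p-1)/2}$ and by the Jacobian $\prod_{i<j}(l_i-l_j)\prod_i l_i$. This shows that $\pi_0$ can be normalized so that its marginal measure is $\prod_{i<j}t_{ij}\,dx\,d\Gamma$. With this normalization, the marginal measure of any prior $\pi$ is

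$$\frac{m_\pi(S)}{m_0(S)}\prod_{i<j}t_{ij}\;dx\,d\Gamma . \tag{6}$$

## 3. Minimaxity of the closed-form estimator

Put

$$e_{ij}=1-|t_{ij}|,\qquad E_i=\sum_{j=1}^p e_{ij},\qquad K_{ij}=\sum_{k=1}^p(1-t_{ik}t_{jk}).$$

Note that $e_{ii}=1$ and $E_i\le\sum_j(1+t_{ij})\le u_i$. We shall prove

$$U_0\le-\frac16\sum_i\frac{E_i-1}{u_i^2}. \tag{7}$$

By Lemma 5, this gives the risk bound in Theorem 1.

The subtraction formula for $\tanh$ gives $t_{ik}-t_{jk}=t_{ij}(1-t_{ik}t_{jk})$, so $u_i-u_j=t_{ij}K_{ij}$. Also $2\partial_iu_i=\sum_{j\ne i}(1-t_{ij}^2)$ and $\sum_i(d_i-n)\psi_i=\sum_{i<j}(\psi_i-\psi_j)$. Substitution in (2) yields

$$U_0=\sum_i g(d_i/u_i)-\sum_i\sum_{j\ne i}\frac{1-t_{ij}^2}{u_i^2}-\sum_{i<j}\frac{e_{ij}K_{ij}}{u_iu_j}. \tag{8}$$

### The negative terms

Since $1-t_{ij}^2\ge e_{ij}$, the second sum in (8) is at least $\sum_i(E_i-1)/u_i^2$.

For $1\ge a\ge b\ge-1$, checking the three sign patterns shows that

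$$(1-|a|)+(1-|b|)+(a-b)\le2(1-ab).$$

For $i<j$, apply this with $a=t_{ik}$, $b=t_{jk}$ and sum over $k$. This gives $E_i+E_j+u_i-u_j\le2K_{ij}$. Since $u_i\ge u_j\ge E_j$,

$$E_i\frac{u_j}{u_i}+E_j\frac{u_i}{u_j}\le E_i+E_j+(u_i-u_j)\le2K_{ij}.$$

Multiplying by $e_{ij}/(2u_iu_j)$ and summing, we obtain

$$\sum_{i<j}\frac{e_{ij}K_{ij}}{u_iu_j}\ge\sum_i\frac{E_i(E_i-1)}{2u_i^2}. \tag{9}$$

### The positive term

When $n$ is close to $p$, a single term $g(d_i/u_i)$ can be of order $\log p$. We therefore bound the sum by a telescoping argument. Let

$$\delta_i=u_i-d_i,\qquad D_i=\sum_{j>i}\delta_j\quad(0\le i\le p),\qquad Q_i=(\delta_i+1)^2+4D_i .$$

With $a_i=\sum_{j>i}e_{ij}$ and $b_i=\sum_{k<i}e_{ki}$, we have

$$\delta_i=b_i-a_i,\qquad E_i=1+a_i+b_i,\qquad D_i=\sum_{k\le i<j}e_{kj}\ge0,\qquad D_0=D_p=0.$$

The addition formula for $\tanh$ gives $e_{kj}\le e_{ki}e_{ij}$ for $k\le i<j$. Thus $D_i\le(1+b_i)a_i$, and

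$$Q_i\le E_i^2\le u_i^2 . \tag{10}$$

For $w<1$ define $\phi(w)=\sum_{k\ge3}w_+^k/k$. This function is convex, and $g(1-w)\le w^2/2+\phi(w)$.

**Lemma 6.** $\displaystyle\sum_i\phi(\delta_i/u_i)\le\sum_i\frac{2D_i+\delta_i+|\delta_i|/3}{u_i^2}$.

*Proof.* For $u>0$ and $s,D\ge0$, put $h=(u-s)_+$ and

$$P(u,s,D)=\frac u2\int_0^{h/u}\phi(w)\,dw-\frac{hD+h^3/6}{u^2}.$$

We claim that for $s>0$, $P$ is nonincreasing in $u$ on the set where $(u-s)^2+4D\le u^2$. This set is a half-line extending to $+\infty$.

The function $P$ is continuous and vanishes for $u\le s$. For $u>s$ put $w=1-s/u$. Since $(1-w)\phi'(w)=w^2$, we have $\int_0^w\phi+(1-w)\phi(w)=w^3/3$. Differentiation then gives

$$-\partial_uP=\tfrac12w^2(1-w)+(1-2w)D/u^2 .$$

This is nonnegative if $w\le1/2$. If $w>1/2$, the constraint $D/u^2\le(1-w^2)/4$ shows that it is at least $(1-w)^2/4$. The claim follows.

In particular $P(u,s,0)\le0$ for $s>0$. Also $P(u,0,0)=0$, because $\int_0^1\phi=1/3$.

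Now set

$$P_i^-=P(u_i,d_i-1,D_i),\qquad P_i^+=P(u_i,d_i+1,D_{i-1}),\qquad P_{p+1}^+=0 .$$

Then $P_i^+=0$ whenever $\delta_i\le1$. In particular $P_1^+=0$, since $\delta_1=-a_1\le0$. Moreover

$$P_i^-\le P_{i+1}^+ . \tag{11}$$

For $i=p$ this holds because $D_p=0$. For $i<p$ it follows from the claim, since $u_i\ge u_{i+1}$, $d_i-1=d_{i+1}+1$, and $(\delta_{i+1}-1)^2+4D_i=Q_{i+1}\le u_{i+1}^2$.

The lemma follows by summation once we show that

$$\phi(\delta_i/u_i)\le\frac{2D_i+\delta_i+|\delta_i|/3}{u_i^2}+P_{i+1}^+-P_i^+ . \tag{12}$$

Since $d_i\ge1$, we have $(\delta_i+1)/u_i\le1$. Jensen's inequality and (11) give

$$\phi(\delta_i/u_i)\le\frac{u_i}2\int_{(\delta_i-1)/u_i}^{(\delta_i+1)/u_i}\phi\le P_{i+1}^+-P_i^++\frac{T_i}{u_i^2},$$

where

$$T_i=hD_i+\frac{h^3}6-\bar hD_{i-1}-\frac{\bar h^3}6,\qquad h=(\delta_i+1)_+,\quad \bar h=(\delta_i-1)_+ .$$

There are three cases.

*Case 1: $\delta_i>1$.* Using $D_{i-1}=D_i+\delta_i$, we find $T_i=2D_i+\delta_i+1/3$. This gives (12).

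*Case 2: $\delta_i\le1$, $i<p$ and $\delta_{i+1}>1$.* Here $\delta_i\ge\delta_{i+1}-2>-1$, so $0<h\le2$ and $\bar h=0$. Also $D_i\ge\delta_{i+1}>1$. Therefore

$$T_i-2D_i-\delta_i=-(2-h)D_i+\frac{h^3}6-h+1\le\frac{h^3}6-1\le\frac{|\delta_i|}3 .$$

The last inequality is clear for $h\le1$. For $1\le h\le2$ it follows by convexity from its validity at the endpoints.

*Case 3: $\delta_i\le1$, and either $i=p$ or $\delta_{i+1}\le1$.* Here $P_i^+=P_{i+1}^+=0$ and $2D_i+\delta_i=D_i+D_{i-1}\ge0$. The series for $\phi$ gives directly

$$\phi(\delta_i/u_i)\le\frac{(\delta_i)_+^3}{3u_i^2d_i}\le\frac{|\delta_i|}{3u_i^2}.$$

So (12) holds in every case. ∎

We have $\delta_i^2/2+2D_i+\delta_i=(Q_i-1)/2$ and $|\delta_i|\le E_i-1$. Lemma 6 and (10) therefore give

$$\sum_i g(d_i/u_i)\le\sum_i\frac1{u_i^2}\left(\frac{E_i^2-1}2+\frac{E_i-1}3\right).$$

Inserting this and (9) in (8),

$$U_0\le\sum_i\frac{E_i-1}{u_i^2}\left(\frac{E_i+1}2+\frac13-1-\frac{E_i}2\right),$$

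which is (7). From (7) and (8) we also record

$$-Ce^{-z}\le U_0\le-ce^{-z}. \tag{13}$$

## 4. Reweighting the prior

### The posterior under $\pi_0$

Let $\mathbb E_x$ denote posterior expectation under $\pi_0$ at $S=\operatorname{diag}(e^{x_i})$. Put $V=S^{1/2}\Omega S^{1/2}$ and $\xi=\theta-x$.

By the computation leading to (5), $V$ has the law of $ZZ'$, where $Z=[Z_0,Z_1,Z_2]$ has independent blocks. The block $Z_0$ is a standard Gaussian $p\times(n-p+1)$ matrix. Each of $Z_1,Z_2$ has entries $c_{ij}\zeta_{ij}$, where $c_{ij}=\sqrt{l_i/(l_i+l_j)}$ and $\zeta$ is skew-symmetric with independent standard Gaussian entries above the diagonal.

We use the Carbery–Wright inequality [6]: a nonzero polynomial $\mathcal P$ of degree at most $k$ in independent standard Gaussian variables satisfies

$$\Pr\big(|\mathcal P|\le\varepsilon(\mathbb E\mathcal P^2)^{1/2}\big)\le Ck\varepsilon^{1/k}.$$

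**Lemma 7.** *The following hold uniformly for $x\in\mathcal C$.*

*(a) Every positive moment of $\|V\|$ is bounded, $e^{-\xi_i}\le\|V\|$, and $\mathbb E_xe^{c|\xi|}\le C$.*

*(b) For a measurable function $\varphi$ of polynomial growth and a multi-index $\alpha\ne0$,*

$$\partial^\alpha\mathbb E_x\varphi(\theta)=\mathbb E_x[\varphi(\theta)\Pi_\alpha],$$

*where $\Pi_\alpha$ does not depend on $\varphi$, $\mathbb E_x\Pi_\alpha=0$, and $\mathbb E_x\Pi_\alpha^2\le C_\alpha$.*

*(c) If $\mu(x)$ is $\mathbb E_x\xi_j$ or $\mathbb E_x\xi_j\xi_k$, then $|\mu|\le C$ and $|\partial_i\mu|+|\partial_i^2\mu|\le Ce^{-cz}$.*

*Proof.* (a) The moments of $\|V\|$ are bounded because $c_{ij}\le1$.

Let $\mathcal P$ be the determinant formed from columns $2,\dots,p$ of $Z_1$ and the first column of $Z_0$. The monomial $\zeta_{12}\zeta_{23}\cdots\zeta_{p-1,p}(Z_0)_{p1}$ arises from exactly one term of this determinant. Indeed, column 1 of $Z_1$ is absent, so $\zeta_{12}$ must come from column 2, then $\zeta_{23}$ from column 3, and so on. Its coefficient has absolute value $\prod_i c_{i,i+1}\ge2^{-(p-1)/2}$.

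This monomial is orthogonal in $L^2$ to every other monomial of degree $p$. Hence $\mathbb E\mathcal P^2\ge2^{1-p}$. By Cauchy–Binet,

$$\lambda_{\min}(V)\ge\frac{\det V}{\|V\|^{p-1}}\ge\frac{\mathcal P^2}{\|V\|^{p-1}}.$$

The Carbery–Wright and Cauchy–Schwarz inequalities now give $\mathbb E_x\lambda_{\min}(V)^{-c}\le C$ for some $c>0$. Finally, $\lambda_{\min}(V)S^{-1}\preceq\Omega\preceq\|V\|S^{-1}$ implies $\lambda_{\min}(V)\le e^{-\xi_i}\le\|V\|$. This proves (a).

(b) By (a), the Laplace transform of $|\varphi(\theta)|\nu_0$ is finite on the open cone, so we may differentiate under the integral. The derivative in $x_i$ of the log posterior density is $(u_i-V_{ii})/2$, with $V_{ii}=e^{x_i}\Omega_{ii}$. By induction, $\Pi_\alpha$ is a polynomial in $V_{11},\dots,V_{pp}$ with bounded coefficients. Taking $\varphi=1$ shows that it has mean zero.

(c) At a point $x^0$, write $\xi=(\theta-x^0)-(x-x^0)$. Parts (a) and (b) then show that $\mu$ and its derivatives up to order three are bounded on $\mathcal C$.

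Define $V^\infty$ from the same Gaussian variables, with $c_{ij}$ replaced by $\mathbf 1\{i<j\}$. This changes each $c_{ij}$, $i\neq j$, by $O(e^{-z/2})$. The moment bounds for $\|V\|$ and $\lambda_{\min}(V)$ also hold for $V^\infty$, with the same proof.

Let $I=\{p-k+1,\dots,p\}$ and $J_k=\exp(-\sum_{i\in I}\xi_i)$. Then $J_k$ is $\prod_{i\in I}l_i$ times the largest eigenvalue of the $k$th compound matrix of $\Omega$. That eigenvalue lies between the diagonal entry indexed by $I$ and the trace. Writing $V_I$ for the principal submatrix, we get

$$\det V_I\le J_k\le\det V_I+Ce^{-z}\|V\|^k .$$

Hence $|J_k-\det V_I^\infty|\le Ce^{-z/2}\mathcal N^{2k}$, where $\mathcal N$ is the Euclidean norm of all the Gaussian variables. Both $J_k$ and $\det V_I^\infty$ have a bounded negative moment. Apply

$$|\log a-\log b|\le s^{-1}\left(\frac{|a-b|}{\min(a,b)}\right)^s\qquad(0<s\le1)$$

with a small fixed $s$, for each $k$. It follows that $\|\xi-\xi^\infty\|_{L^2}\le Ce^{-cz}$ for a random vector $\xi^\infty$ that does not depend on $x$. Thus $|\mu-\mu^\infty|\le Ce^{-cz}$ for a constant $\mu^\infty$.

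If $z\ge2$ and $0<h\le1$, central differences with step $h$ and the bound on third derivatives give

$$|\partial_i\mu|+|\partial_i^2\mu|\le C(e^{-cz}h^{-2}+h).$$

Take $h=e^{-cz/3}$. For $z<2$, boundedness suffices. ∎

### The change in risk

Call a positive function $f$ on $\mathcal C$ *$\kappa$-tempered* if

$$f(x')\le\kappa(1+|x-x'|)^\kappa f(x)\qquad\text{for all }x,x'\in\mathcal C.$$

Sums, products and fixed real powers of tempered functions are tempered, with constants depending only on the original ones. The function $z$ is tempered.

Call a pair $(H,\eta)$ *$\kappa$-regular* if both functions are $\kappa$-tempered, $H\in C^3(\mathcal C)$, and

$$\eta\le1/z,\qquad|\partial^\alpha H|\le\kappa H\eta z^{1-|\alpha|}\quad(1\le|\alpha|\le3). \tag{14}$$

Since $\eta\le1/z$, the derivative bounds in (14) are preserved under products, after a change of $\kappa$.

For any tempered $H$, let $\pi_H=H(\theta)^2\pi_0$ and $M(x)=\mathbb E_xH(\theta)^2$. Then $M=m_{\pi_H}/m_0$ is a smooth symmetric function on $\mathbb R^p$. The Bayes rule is

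$$\hat\Sigma_H=\Gamma\operatorname{diag}(l_i/u_i^H)\Gamma',\qquad u_i^H=u_i-2\partial_i\log M=\frac{\mathbb E_x[H(\theta)^2V_{ii}]}{M(x)} . \tag{15}$$

Let $U_H$ denote (2) for $\psi_i=1/u_i^H$.

**Proposition 8.** *There is $\varepsilon_0=\varepsilon_0(n,p,\kappa)>0$ with the following property. If $(H,\eta)$ is $\kappa$-regular and $\sup\eta\le\varepsilon_0$, then Lemma 5 applies to $\hat\Sigma_H$, and on $\mathcal C$ we have $H^2/2\le M\le2H^2$ and*

$$M=H^2(1+O(\eta)),\qquad u_i^H=u_i+O(\eta),\qquad U_H=U_0+8\frac{\Delta H}H+O\Big(\frac\eta{z^2}\Big).$$

*The implied constants depend only on $(n,p,\kappa)$.*

*Proof.* Put $W=H^2$. Fix $x^0\in\mathcal C$, and let $\mathcal T$ be the second-order Taylor polynomial of $W$ at $x^0$. Convexity of $\mathcal C$, (14) and temperedness give

$$|W(\theta)-\mathcal T(\theta)|\le C\,(W\eta z^{-2})(x^0)\,(1+|\theta-x^0|)^C\qquad(\theta\in\mathcal C).$$

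By Lemma 7(a,b), this remainder contributes $O(W\eta z^{-2})$ to $M$ and to its first two derivatives at $x^0$. The polynomial contributes

$$\mathbb E_x\mathcal T(\theta)=\mathcal T(x)+\sum_j\partial_j\mathcal T(x)\,\mathbb E_x\xi_j+\frac12\sum_{j,k}\partial_j\partial_k\mathcal T\;\mathbb E_x\xi_j\xi_k .$$

Differentiate at $x^0$ and use Lemma 7(c) and (14). Since $x^0$ is arbitrary, we obtain on $\mathcal C$

$$M=W+O(W\eta),\qquad\partial_iM=\partial_iW+O(W\eta/z),\qquad\partial_i^2M=\partial_i^2W+O(W\eta/z^2).$$

Every second derivative of $M$, including the mixed ones, is $O(W\eta)$. This follows from Lemma 7(b) with $\varphi=W-W(x^0)$.

Put $v_i=\partial_i\log M$. For small $\varepsilon_0$, using $\eta\le1/z$, we get $W/2\le M\le 2W$ and

$$|v_i|+|\nabla v_i|\le C\eta,\qquad v_i=2\partial_i\log H+O(\eta/z),\qquad\partial_iv_i=2\partial_i^2\log H+O(\eta/z^2).$$

Hence $u_i^H=u_i+O(\eta)\ge1/2$. The functions $\gamma_i=1/u_i^H-1/u_i$ satisfy $|\gamma_i|+|\nabla\gamma_i|\le C\eta$, so Lemma 5 applies.

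We now evaluate (3). Using $u_i=d_i+O(e^{-z})$ and $\partial_iu_i=O(e^{-z})$,

$$2\partial_i\gamma_i=\frac{4\partial_iv_i}{(u_i^H)^2}+O(\eta e^{-z})=\frac8{d_i^2}\,\partial_i^2\log H+O(\eta/z^2),$$

$$g(1+u_i\gamma_i)=\frac{2v_i^2}{u_i^2}+O(\eta^3)=\frac8{d_i^2}(\partial_i\log H)^2+O(\eta/z^2).$$

These terms sum to $8\Delta H/H+O(\eta/z^2)$.

It remains to bound the middle sum in (3). If $x_i-x_j\ge1$, its $(i,j)$ term is $O(\eta e^{-z})$.

Suppose $x_i-x_j<1$, so that $z<2$. Let $x'$ be $x$ with coordinates $i$ and $j$ exchanged. By symmetry, $\gamma_j(x)=\gamma_i(x')$. The decreasing rearrangement of any point of the segment $[x,x']$ lies within distance $\sqrt2$ of $x$. Symmetry and temperedness therefore give $|\nabla\gamma_i|\le C\eta(x)$ on this segment. So $|\gamma_i-\gamma_j|\le C\eta\,(x_i-x_j)$, and the term is $O(\eta)=O(\eta/z^2)$. ∎

## 5. Admissibility and the proofs of Theorems 1 and 2

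We use Blyth's method [2], in the spirit of Brown and Hwang [5].

**Lemma 9.** *Let $H$ be tempered. Suppose that $M/H^2$ and the $u_i^H$ are bounded above and away from zero, and that*

$$\int_{\mathcal C\cap\{|x|\le T\}}H^2\,dx\le C(1+T)^2\qquad(T\ge0). \tag{16}$$

*Then $\hat\Sigma_H$ is admissible.*

*Proof.* Constants here may depend on $H$. Since $cS\preceq\hat\Sigma_H\preceq CS$, the risk of $\hat\Sigma_H$ is bounded.

Let $\tilde{\mathbb E}_x$ be posterior expectation under $\pi_H$. Its density relative to $\mathbb E_x$ is at most $C(1+|\xi|)^C$. So Lemma 7(a) also holds for $\tilde{\mathbb E}_x$, with other constants.

For small $s>0$ put

$$k_s(x)=\exp\big(-(1+|x|)^s\big),\qquad\varepsilon_s(x)=s(1+|x|)^{s-1}\le s .$$

The mean value theorem gives

$$\left|\log\frac{k_s(\theta)}{k_s(x)}\right|\le\min\big\{s|\xi|,\ \varepsilon_s(x)|\xi|(1+|\xi|)\big\}.$$

Therefore $\tilde{\mathbb E}_x\big(k_s(\theta)/k_s(x)-1\big)^2\le C\varepsilon_s(x)^2$, uniformly in small $s$. This has two consequences for the prior $k_s(\theta)\pi_H$.

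- By (6), its marginal density is at most $CH^2k_s$. By (16), it is a finite measure.
- If $\tilde{\mathbb E}_xY^2$ is bounded, the posterior means of $Y$ under $\pi_H$ and $k_s\pi_H$ differ by $O(\varepsilon_s(x))$.

Let $\hat\Sigma^{(s)}$ be its Bayes rule. Taking $Y=V_{ii}$ and using (15), we get $L(\hat\Sigma_H,\hat\Sigma^{(s)})\le C\varepsilon_s^2$. The function $k_s\varepsilon_s^2$ decreases with $|x|$. So (4), (16) and integration by parts give

$$\begin{aligned}\int\big[R(\hat\Sigma_H,\cdot)-R(\hat\Sigma^{(s)},\cdot)\big]k_s\,d\pi_H&\le C\int_{\mathcal C}H^2k_s\varepsilon_s^2\,dx\\&\le Cs^2+Cs^2\int_1^\infty v^{2s-1}e^{-v^s}dv\le Cs .\end{aligned}$$

Suppose an estimator dominates $\hat\Sigma_H$. It differs from $\hat\Sigma_H$ on a set of positive Lebesgue measure. By strict convexity of the loss, the average $\bar\Sigma$ of the two has strictly smaller risk than $\hat\Sigma_H$ at every $\Sigma$. Since $\hat\Sigma^{(s)}$ is Bayes,

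$$\int\big[R(\hat\Sigma_H,\cdot)-R(\bar\Sigma,\cdot)\big]k_s\,d\pi_H\le Cs .$$

As $s\to0$ we have $k_s\to e^{-1}$ pointwise, and Fatou's lemma gives a contradiction. ∎

### Proof of Theorem 1

The Bayes property and the risk bound were proved in Sections 2 and 3. If $p=2$, Lemma 9 applies with $H=M=1$, so $\hat\Sigma_0$ is admissible.

If $p\ge3$, we use a logarithmic shrinkage of the kind in [3, 7]. Take $\gamma=-\varepsilon x/(1+|x|^2)$ in (3). The middle sum is nonpositive, so

$$U(\psi)-U_0\le\frac{-2\varepsilon(p-2)+C\varepsilon^2}{1+|x|^2}.$$

This is negative for small $\varepsilon>0$. Hence $\hat\Sigma_0$ is inadmissible. ∎

### Proof of Theorem 2

Take $A\ge1$. In the first three steps, constants do not depend on $A$. Write $H=F\rho^{-\beta}$, where

$$y_k=x_k-x_{k+1},\qquad F_1=\sum_k(1+y_k)^{3/4},\qquad F=A+F_1,\qquad\rho^2=A^4+r^2 .$$

Put $\eta=z^{-1/4}/F$. Since $F\ge\max(A,z^{3/4})$, we have $\eta\le\min(1/A,1/z)$.

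*Step 1: regularity.* The functions $H$ and $\eta$ are tempered uniformly in $A$. For $1\le|\alpha|\le3$,

$$|\partial^\alpha F|\le Cz^{3/4-|\alpha|}=CF\eta z^{1-|\alpha|},\qquad|\partial^\alpha\rho^{-\beta}|\le C\rho^{-\beta-|\alpha|}.$$

In both cases (P) and (S) we have $1+y_k\le C\rho$ and $F\le C\rho^{3/4}$. Hence $\rho^{-1}\le C\eta$ and $\rho^{-|\alpha|}\le C\eta z^{1-|\alpha|}$. So $(H,\eta)$ is $\kappa$-regular with $\kappa$ independent of $A$. Proposition 8 applies for large $A$, and it gives assertion 2.

*Step 2: superharmonicity.* First,

$$\Delta F=-\frac3{16}\sum_k(d_k^{-2}+d_{k+1}^{-2})(1+y_k)^{-5/4}\le-c_1z^{-5/4}.$$

Next, $\partial_i(r^2/2)=d_i^2(x_i-\bar x)$. Here $\bar x=0$ in case (P), and $\bar x=\sum_j d_j^2x_j/\sum_j d_j^2$ in case (S). In both cases

$$\Delta(r^2/2)=N,\qquad\sum_i d_i^{-2}\big(\partial_i(r^2/2)\big)^2=r^2.$$

Since $\sum_i\partial_iF=0$, it follows that

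$$\rho^\beta\Delta H=\Delta F+\frac\beta{\rho^2}\left[F\Big((\beta+2)\frac{r^2}{\rho^2}-N\Big)-2\,x\cdot\nabla F\right].$$

Now $\beta+2-N=4/3$, and $x\cdot\nabla F=\frac34\sum_ky_k(1+y_k)^{-1/4}\ge\frac34(F_1-p)$. Therefore

$$\rho^\beta\Delta H\le-c_1z^{-5/4}+\frac\beta{6\rho^2}(8A+9p-F_1).$$

The last term is at most $CA^{-3}$. Where it is positive, $z^{3/4}\le F_1\le CA$, and so $z^{-5/4}\ge cA^{-5/3}$. Thus for large $A$,

$$\frac{\Delta H}H\le-\frac{c_1}2\,\frac{z^{-5/4}}F=-\frac{c_1}2\,\frac\eta z\qquad\text{on }\mathcal C .$$

*Step 3: minimaxity.* Proposition 8 and (13) give

$$U_H\le-c_2e^{-z}-4c_1\frac\eta z+C_2\frac\eta{z^2}.$$

Put $z_0=C_2/c_1$. If $z\ge z_0$, the last two terms have a negative sum. If $z<z_0$, then $U_H\le-c_2e^{-z_0}+C_2/A$, which is negative for large $A$. By Lemma 5, $R(\hat\Sigma_H,\Sigma)<R^*$ for every $\Sigma$.

*Step 4: admissibility.* Fix such an $A$. We have $H^2\le C\rho^{17/6-2N}$.

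In case (P), $N=p\ge3$, so $2N-17/6>N$ and $H^2$ is integrable. By (6), $\pi_H$ has finite mass.

In case (S), $N=p-1\ge2$, so $H^2\le C(1+r)^{1-N}$. Here $r$ is a norm on the $N$-dimensional quotient $\mathbb R^p/\mathbb R(1,\dots,1)$. In the integral (16), the quotient contributes $O(1+T)$ and the remaining direction contributes $O(T)$.

So (16) holds in both cases, and Lemma 9 gives admissibility.

Orthogonal equivariance is clear from (15). In case (S), both $H$ and the law of $\xi$ are unchanged when the same constant is added to all coordinates. So $M$ is unchanged too, and $\hat\Sigma_H$ is scale equivariant. ∎

## 6. Proof of Theorem 3

Let $p=2$. Suppose $\hat\Sigma$ is minimax and Bayes for a probability measure $\pi$. Its Bayes risk is finite. By (4), after a change on a null set,

$$\hat\Omega:=\hat\Sigma^{-1}=-2\nabla\log m_\pi .$$

Put $y=x_1-x_2$, $z=1+y$, $t=\tanh(y/2)$ and $r^2=d_1^2x_1^2+d_2^2x_2^2$. Define the smooth function

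$$f(x)=\int\log\frac{m_\pi}{m_0}\big(\Gamma\operatorname{diag}(e^{x_i})\Gamma'\big)\,d\Gamma .$$

By Jensen's inequality and (6),

$$\int_{\mathcal C}t\,e^f\,dx\le1 . \tag{17}$$

We shall show that minimaxity forces this integral to diverge. By homogeneity, the image of the measure $y^2r^{-4}dx$ on $\mathcal C$ under $r$ is $c_0\,dr/r$ for some $c_0>0$.

**Step 1: $\operatorname{tr}(S\hat\Omega(S))$ is bounded.** Fix $S_0$, and let $\tau=\operatorname{tr}(S_0\hat\Omega(S_0))$. The map $\hat\Omega$ is the gradient of a concave function. So for $0\prec S\preceq S_0/2$,

$$\operatorname{tr}\big(S_0\hat\Omega(S)\big)\ge\operatorname{tr}\big((S_0-S)\hat\Omega(S)\big)\ge\operatorname{tr}\big((S_0-S)\hat\Omega(S_0)\big)\ge\tau/2 .$$

For such $S$, the matrix $S_0\hat\Omega(S)$ has an eigenvalue at least $\tau/4$. Hence $L(\hat\Sigma(S),S_0)\ge\log(\tau/4)-1$. Under $\Sigma=S_0$, the event $S\preceq S_0/2$ has a positive probability that does not depend on $S_0$. The risk is at most $R^*$, so $\tau\le C$.

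**Step 2: test priors.** In this section let

$$\rho^2=A^2+r^2,\qquad\varphi(r)=\rho^{-1}(1+\rho^2/T^2)^{-1},\qquad H=(A+y)\varphi(r),\qquad\eta=\frac1{A+y},$$

where $T\ge A\ge2$. We have $z\le A+y\le C\rho$ and $|\partial^\alpha\varphi|\le C\varphi\rho^{-|\alpha|}$. So $(H,\eta)$ is regular, uniformly in $A$ and $T$. Fix $A$ large enough for Proposition 8. From now on constants may depend on $A$ and $\pi$, but not on $T$.

The prior $\pi_H$ has marginal density $q=tM$. It is finite because $H\le CT^2\rho^{-2}$. Let $\ell(x)$ be the average over $\Gamma$ of $L(\hat\Sigma,\hat\Sigma_H)$. By (4), minimaxity of $\hat\Sigma$ and Lemma 5,

$$\int q\ell\,dx\le\int\big[R^*-R(\hat\Sigma_H,\cdot)\big]d\pi_H=-\int qU_H\,dx .$$

We have $q=H^2(1+O(1/z))$ and $\Delta H/H=O(z^{-2})$. Proposition 8 and (13) then give

$$qU_H=8H\Delta H+O(H^2z^{-3})=8H\Delta H+O(z^{-1}\rho^{-2}).$$

The error is integrable over the half-plane $\mathcal C$. Also

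$$\Delta H=(A+y)(\varphi''+\varphi'/r)+2y\varphi'/r.$$

On $1\le r\le T$, the function $\varphi$ and its first two derivatives agree with those of $1/r$ up to a relative error $O(r^{-2}+r^2T^{-2})$. So on this region

$$-H\Delta H=y^2r^{-4}+O(r^{-4}+T^{-2}).$$

For $r\le1$, $H\Delta H$ is bounded. For $r\ge T$, it is $O(T^4r^{-6})$. Therefore

$$\int q\ell\,dx\le8c_0\log T+C . \tag{18}$$

**Step 3: a lower bound for $\ell$.** Let $Y=\Gamma'\hat\Sigma_H^{1/2}\hat\Omega\,\hat\Sigma_H^{1/2}\Gamma$. Then $L(\hat\Sigma,\hat\Sigma_H)=\operatorname{tr}g(Y^{-1})$. By Step 1, $0\prec Y\preceq C_1I$.

On $(0,C_1]$ we have both $g(1/v)\ge c(v-1)^2$ and $g(1/v)\ge\frac12(v-1)^2-C|v-1|^3$. Hence, for every real $\sigma$,

$$g(1/v)\ge\sigma(v-1)-\tfrac12\sigma^2-C|\sigma|^3 .$$

To see this, use the first bound when $|v-1|\ge|\sigma|/c$, and the second otherwise.

Apply this inequality to $Y$ by functional calculus with $\sigma=\sigma_i$, take the $i$th diagonal entry, and sum over $i$. We have $Y_{ii}=-2\partial_i\log m_\pi/u_i^H$, with $\Gamma$ held fixed, and $u_i^H=-2\partial_i\log(m_0M)$. Averaging over $\Gamma$ gives, for any vector $\sigma=\sigma(x)$,

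$$\ell\ge-2\sum_i\frac{\sigma_i}{u_i^H}\,\partial_i(f-\log M)-\tfrac12|\sigma|^2-C|\sigma|^3 . \tag{19}$$

Choose a smooth nonincreasing function $\chi$ that equals 1 on $[0,1]$ and 0 on $[2,\infty)$. Put

$$J(x)=8\big[\chi(r/T)-\chi(r)\big]\,y^2r^{-4}\,x,\qquad\sigma_i=\frac{u_i^HJ_i}{2q}.$$

The field $J$ is supported in $1\le r\le2T$ and vanishes on $y=0$. Since $t\ge y/(2+y)$, we have $y^2\le t(A+y)^2$. So on the support of $J$,

$$y^2/q\le r^2\big(1+O(z^{-1}+r^2T^{-2})\big),\qquad\sum_i(u_i^Hx_i)^2=r^2\big(1+O(z^{-1})\big).$$

It follows that $|\sigma|\le C/r$ and

$$\tfrac12q|\sigma|^2\le8y^2r^{-4}+O(r^{-3}+T^{-2}).$$

Since $q$ is bounded,

$$\int q\big(\tfrac12|\sigma|^2+C|\sigma|^3\big)dx\le8c_0\log T+C.$$

Multiply (19) by $q$, integrate by parts, and use (18). This gives

$$\int(f-\log M)\operatorname{div}J\,dx\le16c_0\log T+C . \tag{20}$$

**Step 4: conclusion.** The field $y^2r^{-4}x$ has divergence zero, because $y^2r^{-4}$ is homogeneous of degree $-2$. Therefore

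$$\operatorname{div}J=8c_0(\omega_1-\omega_T),\qquad\omega_T=-\frac{y^2\chi'(r/T)}{c_0Tr^3}.$$

Each $\omega_T$ is a probability density on $\mathcal C\cap\{T\le r\le2T\}$. On this set $c(y/T)^2\le M\le C$, so rescaling by $T$ shows that $\int\omega_T\log M=O(1)$. Also $\int\omega_1(f-\log M)=O(1)$. Hence (20) yields

$$\int f\omega_T\,dx\ge-2\log T-C .$$

Finally, $\omega_T\le Cy^2T^{-4}\le CtT^{-2}$ on its support. By Jensen's inequality,

$$\int_{\mathcal C\cap\{T\le r\le2T\}}te^f\,dx\ge cT^2\exp\Big(\int f\omega_T\,dx\Big)\ge c'>0$$

for every $T\ge A$. Summing over $T=2^kA$ contradicts (17). ∎

## 7. Proof of Proposition 4

The first coordinate of the estimator in [16] has the form $\psi_1^*=\sum_j\tau_{1j}l_j$. The weights $\tau_{1j}$ are nonnegative, are scale invariant, and sum to $1/(n+2)$. Following the truncation idea of Stein [17], put

$$\tilde\psi_1=\max\Big\{\psi_1^*,\ \frac{\operatorname{tr}S}{np+2}\Big\}.$$

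We have $\psi_1^*\le l_1/(n+2)$ and $p/(np+2)>1/(n+2)$. So $\tilde\psi_1>\psi_1^*$ on a neighbourhood of the identity matrix.

The variable $X=\operatorname{tr}(\Sigma^{-1}S)$ is $\chi^2_{np}$ and is independent of $S/X$. Any scale equivariant estimator $\psi$ satisfies $\psi(S)/\lambda_1=bX$, where $b=\psi(S/X)/\lambda_1$. Given $S/X$, its risk $\mathbb E(bX-1)^2$ is strictly decreasing in $b$ for $b\le1/(np+2)$.

Since $\operatorname{tr}S\le\lambda_1X$, the value of $b$ for the estimator $\operatorname{tr}S/(np+2)$ is at most $1/(np+2)$. So the truncation strictly lowers the conditional risk whenever it acts. Replacing $\psi_1^*$ by $\tilde\psi_1$ therefore strictly lowers the risk at every $\Sigma$. (The proof in [16] fails in its Lemma 4, where the quantity $B$ involves negative moments of chi-square variables that are infinite.)

For the second assertion, use the notation of Lemma 9 to write

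$$\hat\lambda_i=l_i\,\tilde{\mathbb E}_xe^{-\xi_i}\big/\tilde{\mathbb E}_xe^{-2\xi_i}.$$

Both posterior means are unchanged by rescaling $S$, so the estimator is scale equivariant. By Lemma 7(a) and Jensen's inequality, they are bounded above and away from zero. Since $l_i/\lambda_i\le X$, the risk is bounded.

Take $Y=e^{-\xi_i}$ and $Y=e^{-2\xi_i}$ in the proof of Lemma 9. This shows that the Bayes rule $\hat\lambda^{(s)}$ for $k_s\pi_H$ satisfies $|\hat\lambda_i^{(s)}-\hat\lambda_i|\le Cl_i\varepsilon_s$. The excess posterior loss of $\hat\lambda$ under that prior is therefore $O(\varepsilon_s^2)$. The rest of the proof of Lemma 9 uses only this bound and strict convexity of the loss. Hence $\hat\lambda$ is admissible. ∎
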